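\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\op}{\operatorname}
\newcommand{\Ci}{\mathcal{C}^{\infty}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lk}{\mathcal{L}_k}
\newcommand{\Dk}{\mathcal{D}_k}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wt}{\widetilde}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

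\title{Analytic torsion and $L^2$ determinants without curvature positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the second term in the asymptotics of the $L^2$ determinant of the
sections of a large power of an ample line bundle, for any metric with bounded
curvature, of whatever sign. It involves the entropy of the equilibrium
measure. This extends the Bismut--Vasserot formula for the analytic torsion to
all smooth metrics, and gives the optimal speed of equidistribution of Fekete
points for these metrics.
\end{abstract}

\section{Introduction}

The determinant of the $L^2$ scalar product on the holomorphic sections of a
large power of a line bundle appears in several fields: arithmetic
Hilbert--Samuel formulas \cite{GS}, quantization of K\"ahler metrics
\cite{Do}, transfinite diameters \cite{BeBo}, Coulomb gases and the quantum
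Hall effect \cite{ZW}, \cite{KMMW}. Our purpose is to determine its second
asymptotic term when the curvature has no sign, and with it the behaviour of
the holomorphic analytic torsion.

Let $(X,\theta)$ be a compact connected K\"ahler manifold of dimension $n$ with
volume form $dV=\theta^n/n!$. Let $L\to X$ be an ample line bundle and $E\to X$
a holomorphic Hermitian bundle of rank $r$. We write the metrics of $L$ as
$e^{-\phi}$ and call $\phi$ a weight. Its curvature is
$\om_\phi=dd^c\phi=\frac{i}{2\pi}\partial\db\phi$, and $\phi$ is
plurisubharmonic (psh) if $\om_\phi\geqslant0$. We fix a smooth weight $\phi_0$
with curvature $\om_0>0$. Choose a basis of $H^0(X,L^k\otimes E)$ which is
orthonormal for $\phi_0$, let $G_k(\phi)$ be its Gram matrix for the norm
$\int_X|s|^2e^{-k\phi}dV$, and set
$$ \Lk(\phi)=-\log\det G_k(\phi). $$
When $\phi$ is smooth, the analytic torsion is
\begin{gather}\label{eq:def_torsion}
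T_k(\phi)=\sum_{q=1}^n(-1)^{q+1}q\,\zeta_q'(0),
\end{gather}
where $\zeta_q(s)$ is the sum of $\la^{-s}$ over the nonzero eigenvalues of
$\Box=\db\,\db^*+\db^*\db$ on the $(0,q)$-forms with values in $L^k\otimes E$.
Our convention is that $|dz_j|=1$ at a point where
$\theta=i\sum dz_j\wedge d\bar z_j$. The known asymptotics fall into two cases.
\begin{enumerate}
\item If $\phi$ is smooth and $\om_\phi>0$, Bismut and Vasserot \cite{BV}
proved that
\begin{gather}\label{eq:BV}
T_k(\phi)=\frac r2\,k^n\int_Xf_\phi\log(k^nf_\phi)\,dV+o(k^n),
\qquad f_\phi=\frac{\om_\phi^n}{\theta^n}.
\end{gather}
By the anomaly formula, this determines $\Lk(\phi)$ up to $o(k^n)$.
\item If $\phi$ is any continuous weight and $E$ is trivial, Berman and
Boucksom \cite{BeBo} proved that
\begin{gather}\label{eq:BB}
\Lk(\phi)=k^{n+1}\En(P\phi)+o(k^{n+1}).
\end{gather}
Here $P\phi$ is the largest psh weight below $\phi$, and $\En$ is the
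Monge--Amp\`ere energy, recalled in \eqref{eq:def_energie}. For smooth $\phi$,
this determines $T_k(\phi)$ up to $o(k^{n+1})$.
\end{enumerate}

The first case is well understood: there is a complete expansion \cite{Fi}, and
an extension to sequences of line bundles with a spectral gap \cite{LMMW}. The
problem is to reach the precision of \eqref{eq:BV} in the second case. For
H\"older weights, Dinh, Ma and Nguyen \cite{DMN} improved the remainder in
\eqref{eq:BB} by a small power of $k$. On a Riemann surface, Marinescu and
Savale \cite{MS} obtained the torsion asymptotics for a semipositive curvature
vanishing to finite order. For the planar Coulomb gas, the second term was
computed in \cite{LS}, \cite{BBNY} under regularity assumptions on the
equilibrium measure and its support. In dimension $n\geqslant2$ there are
recent results on the Bergman kernel near degenerate points \cite{Chi}. But to
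our knowledge the term of order $k^n$ was not known for general weights, even
smooth semipositive ones.

There are two obstacles. The envelope $P\phi$ is in general not
$\mathcal{C}^2$, even for a smooth $\phi$. And its curvature is degenerate on
the whole open set $\{P\phi<\phi\}$, so that the spectral gap of size $k$ on
which \eqref{eq:BV} rests is lost.

Our approach is related to the semiclassical Heisenberg calculus of Charles
\cite{Ch}. In this calculus, an operator built from the Laplacian at energy $k$
has a symbol, whose value at $x$ is an operator on the tangent space, for the
connection with constant curvature $A=\om(x)$. Freezing the curvature is an
older device \cite{De85}, \cite{Bi}. As in \cite{Ch}, our
symbol is computed one point at a time, and makes sense for every $A$, whatever
its rank. It can therefore be attached to a curvature which is only bounded and
measurable, at its Lebesgue points. In this sense the torsion has a symbol,
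namely $\frac r2f\log f$ with $f=A^n/\theta^n$. We will not use the operator
class of \cite{Ch} itself, which requires a smooth curvature.

The symbol does not see the eigenvalues of size $o(k)$. We control them with a
weak but uniform version of an estimate of Berndtsson \cite{Bn}.

\subsection*{Determinants and torsion}

Let $\W$ be the set of continuous weights $\phi$ such that the current
$\om_\phi$ has bounded coefficients. It contains the weights of class
$\mathcal{C}^{1,1}$. It is the union of the sets
$$ \W_\Lambda=\{\phi\in\W;\ |\phi-\phi_0|\leqslant\Lambda,\
-\Lambda\theta\leqslant\om_\phi\leqslant\Lambda\theta\},\qquad\Lambda>0,$$
and it is preserved by $P$, cf. Section \ref{sec:envelopes}. For $\phi\in\W$
and a smooth closed real $(p,p)$-form $\al$, set
\begin{gather}\label{eq:def_energie}
\En_\al(\phi)=\int_0^1ds\int_X(\phi-\phi_0)\,\al\wedge
\frac{(s\om_\phi+(1-s)\om_0)^{n-p}}{(n-p)!}.
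\end{gather}
We need the energy $\En=\En_1$, and $\En_\gamma$ for the Chern--Weil form
$\gamma=\frac r2c_1(X,\theta)+c_1(E)$. For a psh weight $\psi\in\W$, the
function $f_\psi=\om_\psi^n/\theta^n$ is bounded and nonnegative, and we set
$$ \Ent(\psi)=\int_Xf_\psi\log f_\psi\,dV,\qquad\text{with }0\log0=0. $$

\begin{theo}\label{theo:det}
For any $\phi\in\W$, with $\psi=P\phi$,
$$ \Lk(\phi)=rk^{n+1}\En(\psi)+k^n\Bigl(\En_\gamma(\psi)
+\frac r2\bigl(\Ent(\psi)-\Ent(\phi_0)\bigr)\Bigr)+o(k^n). $$
Moreover, for any $\Lambda$, we have
$\Lk(\phi)=rk^{n+1}\En(P\phi)+\bigo(k^n)$ uniformly in $\phi\in\W_\Lambda$.
\end{theo}

Nothing is assumed on the contact set $\{P\phi=\phi\}$, on its boundary, or on
the way the curvature degenerates.

\begin{theo}\label{theo:torsion}
For any smooth weight $\phi$, with $\psi=P\phi$,
\begin{align*}
T_k(\phi)={}&rk^{n+1}\bigl(\En(\psi)-\En(\phi)\bigr)
+k^n\bigl(\En_\gamma(\psi)-\En_\gamma(\phi)\bigr)\\
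&+\frac r2\,k^n\int_Xf_\psi\log(k^nf_\psi)\,dV+o(k^n).
\end{align*}
In particular, \eqref{eq:BV} holds as soon as $\om_\phi\geqslant0$.
\end{theo}

\subsection*{Fekete configurations}

Assume that $E$ is the trivial Hermitian line bundle, and let
$s_1,\dots,s_{N}$ be our basis of $H^0(X,L^k)$, so $N=N_k$ depends on $k$. A
Fekete configuration of order $k$ is a point $\bx\in X^N$ which maximises
$$ D_\phi(\bx)=|\det(s_i(x_j))|^2\,e^{-k\phi(x_1)-\dots-k\phi(x_N)}. $$
By \cite{BBW}, the empirical measures $\delta_\bx=N^{-1}\sum\delta_{x_j}$ of
these configurations converge to the equilibrium measure
$\mu_\phi=\om_{P\phi}^n/\int_X\om_0^n$. Let $W(\mu,\nu)$ be the Wasserstein
distance, that is the supremum of $\int u\,d(\mu-\nu)$ over the $1$-Lipschitz
functions $u$. For a smooth weight with $\om_\phi>0$, Lev and Ortega-Cerd\`a
\cite{LO} proved that $W(\delta_\bx,\mu_\phi)$ is of order $k^{-1/2}$. Without
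positivity, the known bound in arbitrary dimension was $k^{-\sigma}$ for a small
$\sigma>0$ \cite{DMN}.

\begin{theo}\label{theo:fekete}
For any $\phi\in\W$ there exists $C>0$ such that, for $k$ large, every Fekete
configuration $\bx$ of order $k$ satisfies
$$ C^{-1}k^{-1/2}\leqslant W(\delta_\bx,\mu_\phi)\leqslant Ck^{-1/2}. $$
\end{theo}

\begin{rem} $ $

1. For $E=K_X$ we have $\gamma=-\frac12c_1(X,\theta)$. The coefficient of $k^n$
in Theorem \ref{theo:det} is then half the Mabuchi $K$-energy of $\psi$, up to
normalisation and to a multiple of $\En(\psi)$. So the approximation of the
$K$-energy by determinants, introduced by Donaldson \cite{Do} for smooth
positive weights, holds for all psh weights with bounded Laplacian. This is the
class in which Berman and Berndtsson \cite{BeBe} proved the convexity of the
$K$-energy. Their proof also relies on an almost everywhere limit, that of the
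local Bergman kernels.

2. Ampleness cannot be weakened to bigness. In Section \ref{sec:big} we give a
big line bundle with a smooth psh weight for which $T_k$ is not bounded by any
power of $k$.

3. We obtain no rate for the remainder $o(k^n)$, and we do not treat weights
with unbounded curvature. \qed
\end{rem}

\subsubsection*{Outline of the paper}
Section \ref{sec:anomaly} relates $\Lk$ to the torsion. In Section
\ref{sec:regularisation} we smooth psh weights at a prescribed scale. The symbol
of the heat operator is computed in Section \ref{sec:frozen}, and the small
eigenvalues are counted in Section \ref{sec:small}. Theorem \ref{theo:det} is
proved for psh weights in Section \ref{sec:psh}. The general case and Theorem
\ref{theo:torsion} follow in Section \ref{sec:envelopes}, and Theorem
\ref{theo:fekete} in Section \ref{sec:fekete}. Section \ref{sec:big} contains
the counterexample. All constants may depend on $X$, $\theta$, $L$, $\phi_0$
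and $E$.

\section{Energies and the anomaly formula}\label{sec:anomaly}

\subsubsection*{Weights with bounded curvature}
By elliptic regularity, a weight of $\W$ is locally in the Sobolev space
$W^{2,p}$ for every finite $p$. Products of curvature forms are thus defined
almost everywhere. By mollification, they may be integrated by parts, and for
psh weights they agree with the Bedford--Taylor products. In particular
$\int_Xf_\phi\,dV$ does not depend on $\phi\in\W$. If $\phi$ and $\phi+w$ belong
to $\W$, we have the usual formula
\begin{gather}\label{eq:derivee}
\frac d{dt}\En_\al(\phi+tw)=\int_Xw\,\al\wedge
\frac{\om_{\phi+tw}^{n-p}}{(n-p)!}.
\end{gather}
Since $\dim H^0(X,L^k\otimes E)=\bigo(k^n)$, we have for $\phi,\phi'$ in
$\W_\Lambda$
\begin{gather}\label{eq:lipschitz}
|\En(\phi)-\En(\phi')|+|\En_\gamma(\phi)-\En_\gamma(\phi')|
+k^{-n-1}|\Lk(\phi)-\Lk(\phi')|\leqslant C_\Lambda\sup|\phi-\phi'|.
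\end{gather}

\subsubsection*{Variation of the Quillen metric}
We use the following case of the anomaly formula of Bismut, Gillet and Soul\'e
\cite{BGS}, cf. also \cite[Section 5.5]{MM}. Let $F\to X$ be a holomorphic
bundle without higher cohomology, $h$ a smooth metric of $F$ and
$w\in\Ci(X,\R)$. Let $G_s$ be the Gram matrix of a fixed basis of $H^0(X,F)$
for the metric $h_s=e^{-sw}h$, and let $\tau_s$ be the torsion of $(F,h_s)$,
defined as in \eqref{eq:def_torsion}. Then
$$ (\log\det G_1+\tau_1)-(\log\det G_0+\tau_0)
=-\int_0^1ds\int_Xw\,\op{Td}(X,\theta)\wedge\op{ch}(F,h_s). $$
We apply this to $F=L^k\otimes E$ with $k$ large and $w=k(\phi-\phi_0)$.
Expanding in powers of $k$, we get for any smooth weight $\phi$
\begin{gather}\label{eq:anomalie}
\Lk(\phi)=rk^{n+1}\En(\phi)+k^n\En_\gamma(\phi)+T_k(\phi)-T_k(\phi_0)
+\bigo(k^{n-1}).
\end{gather}
The remainder is a combination of the $\En_\al(\phi)$ for finitely many fixed
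forms $\al$, with coefficients $\bigo(k^{n-1})$. So it is uniform for smooth
$\phi\in\W_\Lambda$.

Replacing $\theta$ by $k\theta$ changes neither $\Lk$ nor the Todd form, and it
replaces $\Box$ by $k^{-1}\Box$. Denoting by $\wt T_k(\phi)$ the torsion for
$k\theta$, we thus have with the same remainder
\begin{gather}\label{eq:anomalie_bis}
\Lk(\phi)=rk^{n+1}\En(\phi)+k^n\En_\gamma(\phi)+\wt T_k(\phi)-\wt T_k(\phi_0)
+\bigo(k^{n-1}).
\end{gather}

\section{Regularisation}\label{sec:regularisation}

In view of \eqref{eq:lipschitz}, a weight may only be changed by a small
multiple of $k^{-1}$. The next lemma does this while preserving semipositivity.
The gluing formula is that of Demailly \cite[Section 3]{De92}.

\begin{lemme}\label{lem:regularisation}
Let $\psi\in\W_\Lambda$ be psh. There are smooth psh weights $\psi^\delta$,
$0<\delta\leqslant\delta_0$, such that
\begin{enumerate}
\item $|\psi^\delta-\psi|\leqslant C\delta^2$, and
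$|\nabla^m\om_{\psi^\delta}|\leqslant C_m\delta^{-m}$ for all $m\geqslant0$,
where $\delta_0$, $C$ and $C_m$ depend only on $\Lambda$;
\item for almost every $x$, in a chart at $x$, the coefficients of
$\om_{\psi^\delta}(x+\delta y)$ converge as $\delta\to0$ to those of
$\om_\psi(x)$, locally uniformly in $y\in\C^n$.
\end{enumerate}
\end{lemme}

\begin{proof}
Cover $X$ by finitely many charts $U_j$ on which $L$ is trivialised, and choose
real functions $\xi_j\in\Ci_0(U_j)$ with $\sum\xi_j^2=1$. Let $\rho\geqslant0$
be a smooth radial function of integral $1$ supported in the unit ball of
$\C^n$. For a function $a$ on $\C^n$, write
$a_\delta=\delta^{-2n}a(\cdot/\delta)$. Computing in $U_j$, set
$\psi_j=\rho_\delta*\psi$. For small $\delta$ this is a smooth psh weight on a
fixed neighborhood of $\op{supp}\xi_j$. Its curvature is
$\rho_\delta*\om_\psi$, whose derivatives of order $m$ are $\bigo(\delta^{-m})$.

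Let $\kappa$ be the Newtonian potential of $\rho$ minus that of the Dirac mass
at the origin. It is integrable, and vanishes outside the unit ball because
$\rho$ is radial. With $\Delta$ the Euclidean Laplacian of $U_j$, we have
\begin{gather}\label{eq:gj}
g_j:=\delta^{-2}(\psi_j-\psi)=\kappa_\delta*\Delta\psi ,
\end{gather}
so $g_j=\bigo(1)$. Define the global weight
$\wt\psi=\psi+\delta^2\log\sum_j\xi_j^2e^{g_j}$. Then
$\wt\psi-\psi=\bigo(\delta^2)$, and near $\op{supp}\xi_\ell$
\begin{gather}\label{eq:recollement}
\wt\psi=\psi_\ell+\delta^2\log\sum_j\xi_j^2e^{g_j-g_\ell}.
\end{gather}
The function $g_j-g_\ell=\delta^{-2}(\psi_j-\psi_\ell)$ is smooth and bounded,
and the derivatives of order $m$ of its Laplacian are $\bigo(\delta^{-m-2})$.
By the interior estimates on balls of radius $\delta$, its own derivatives of
order $m$ are $\bigo(\delta^{-m})$. So \eqref{eq:recollement} shows that
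$\wt\psi$ is smooth, with $\nabla^m\om_{\wt\psi}=\bigo(\delta^{-m})$.

For the lower bound on the curvature, use a local frame of $L$ to write
$\wt\psi=\delta^2\log S$, with $S=\sum\xi_j^2e^{w_j}$ and
$w_j=\delta^{-2}\psi_j$. The functions $p_j=e^{w_j}/S$ are bounded because the
$g_j$ are. Let $\zeta$ be the coordinate of a complex line and
$A_j=\xi_j\partial_\zeta w_j+2\partial_\zeta\xi_j$. Then
\begin{align*}
\partial_\zeta\partial_{\bar\zeta}\log S={}&\sum p_j\bigl(
\xi_j^2\,\partial_\zeta\partial_{\bar\zeta}w_j
+2\xi_j\,\partial_\zeta\partial_{\bar\zeta}\xi_j-2|\partial_\zeta\xi_j|^2\bigr)\\
&+\sum p_j|A_j|^2-\Bigl|\sum p_j\xi_jA_j\Bigr|^2 .
\end{align*}
The second line is nonnegative by the Cauchy--Schwarz inequality, since
$\sum p_j\xi_j^2=1$. As the $w_j$ are psh, we get
$\om_{\wt\psi}\geqslant-C\delta^2\om_0$. Hence
$\psi^\delta=(1-C\delta^2)\wt\psi+C\delta^2\phi_0$ is psh and satisfies the
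first assertion.

Let $x\in\op{supp}\xi_\ell$ be a Lebesgue point of $\om_\psi$. Then
$\om_{\psi_\ell}(x+\delta y)\to\om_\psi(x)$ locally uniformly in $y$. Since
$\Delta\psi$ is bounded and $\kappa$ is integrable with compact support,
\eqref{eq:gj} shows that $g_j(x+\delta y)$ converges locally uniformly to a
constant, for each $j$ such that $x\in\op{supp}\xi_j$. So the logarithm in
\eqref{eq:recollement}, as a function of $y$, converges locally uniformly to a
constant. Its $y$-derivatives being bounded, they converge to $0$. This proves
the second assertion.
\end{proof}

\section{Frozen Laplacians}\label{sec:frozen}

For each $x\in X$, choose holomorphic coordinates $z$ centered at $x$ such that
$\theta(x)=i\sum dz_j\wedge d\bar z_j$. We take them from a finite atlas by
affine changes, so that all estimates are uniform in $x$. Let $B_k(x)$ be the
ball $|z|<k^{-1/2}$.

\begin{defin}
A sequence $(\psi_k)$ of smooth psh weights is admissible if
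$|\psi_k-\phi_0|\leqslant C_0$ and
$|\nabla^m\om_{\psi_k}|\leqslant C_mk^{m/2}$ for all $m\geqslant0$. It freezes
at $x$ to a $(1,1)$-form $A$ of $T_xX$ if the coefficients of $\om_{\psi_k}$ at
$z=k^{-1/2}y$ converge to those of $A$, locally uniformly in $y\in\C^n$.
\end{defin}

In this section and the next one, $(\psi_k)$ is admissible and $k$ is large.
The constants, including the lower bound on $k$, depend on $(\psi_k)$ only
through the $C_m$. Let $D_k=\db+\db^*$ be the operator on forms with values in
$L^k\otimes E$, for the weight $k\psi_k$ and the K\"ahler form $k\theta$. Let
$\Box_k=D_k^2$, and let $\Box_{k,q}$ be its restriction to degree $q$. Schwartz
kernels are taken with respect to $k^ndV$.

Use the coordinates $y=\sqrt k\,z$, and trivialise the bundle of forms with
values in $L^k\otimes E$ by parallel transport along the rays. In such a frame,
a connection with curvature $R$ has the connection form
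$\int_0^1sR(sy)(y,\cdot)\,ds$. The curvature of $L^k$ has, in the coordinates
$y$, the same coefficients as that of $L$ in the coordinates $z$. The other
curvatures tend to $0$, and $k\theta$ tends to the flat metric. So on any fixed
ball $|y|\leqslant R$, the coefficients of $D_k$ are bounded in $\Ci$,
uniformly in $k$ and $x$. By the interior elliptic estimates, for any form
$\al$ of degree $q$,
\begin{gather}\label{eq:elliptique}
|\al(x)|^2\leqslant Ck^n\sum_{j=0}^n\int_{B_k(x)}|\Box_k^j\al|^2\,dV .
\end{gather}
Here the pointwise norms include the weight. They may be computed with
$\theta$ or with $k\theta$, the factor being the same on both sides.

Assume that $(\psi_k)$ freezes at $x$ to $A$. After a unitary change of
coordinates, $A=\frac i{2\pi}\sum a_j\,dz_j\wedge d\bar z_j$ with
$a_j\geqslant0$. The coefficients of $D_k$ then converge in $\Ci_{\op{loc}}$ to
those of the operator $D_A=\db+\db^*$ of $\C^n$, with weight $\sum a_j|y_j|^2$
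and values in $\C^r$. In the language of \cite{Ch}, $D_A$ is the symbol of
$D_k$ at $x$. By Mehler's formula \cite[Section 1.6]{MM}, the trace of
$e^{-tD_A^2}(0,0)$ in degree $q$ is
$$ h_{A,q}(t)=r\prod_{j=1}^n\frac{a_j}{2\pi(1-e^{-ta_j})}
\sum_{|J|=q}e^{-t\sum_{j\in J}a_j}, $$
where $a/(1-e^{-ta})$ means $1/t$ for $a=0$. Let $h_{k,q}(t,x)$ be the trace of
$e^{-t\Box_{k,q}}(x,x)$.

\begin{prop}\label{prop:chaleur} $ $
\begin{enumerate}
\item There are functions $b_{j,k,q}$, bounded uniformly in $k$, such that
$$ \Bigl|h_{k,q}(t,x)-\sum_{j=-n}^0b_{j,k,q}(x)\,t^j\Bigr|\leqslant Ct,
\qquad 0<t\leqslant1. $$
Moreover $0\leqslant h_{k,q}(t,x)\leqslant C$ for $t\geqslant1$.
\item If $(\psi_k)$ freezes at $x$ to $A$, then $h_{k,q}(t,x)\to h_{A,q}(t)$ for
every $t>0$, and $b_{j,k,q}(x)$ converges to the coefficient of $t^j$ in the
expansion of $h_{A,q}$ at $t=0$.
\end{enumerate}
\end{prop}

\begin{proof}
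Let $H(t,\cdot)$ be the usual heat parametrix of $\Box_k$ with pole $x$
\cite[Chapter 2]{BGV}, truncated at a large fixed order and cut off to
$B_k(x)$. Its coefficients solve transport equations. So they are bounded in
$\Ci$ in the coordinates $y$, and they depend continuously on the coefficients
of $\Box_k$. If the order is large enough, $R=(\partial_t+\Box_k)H$ satisfies
$\|\Box_k^jR(t)\|\leqslant Ct$ for $j\leqslant n$ and $t\leqslant1$, in the
$L^2$ norm of $k\theta$. By Duhamel's formula,
$$ e^{-t\Box_k}(\cdot,x)-H(t,\cdot)=-\int_0^te^{-(t-s)\Box_k}R(s)\,ds. $$
The heat operator is a contraction which commutes with $\Box_k$. So by
\eqref{eq:elliptique}, the value at $x$ of the right-hand side is $\bigo(t^2)$.
This gives the expansion. The bound for $t\geqslant1$ follows because
$h_{k,q}$ is nonnegative and nonincreasing in $t$.

Assume now that $(\psi_k)$ freezes at $x$. Let $v$ and $v'$ be smooth compactly
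supported forms on $\C^n$. By finite propagation speed, $v_s=e^{isD_A}v$ is
smooth, with support in a fixed ball for bounded $s$. So for large $k$ we may
view it as a form on $X$, and
$$ \|e^{isD_k}v-v_s\|\leqslant
\Bigl|\int_0^s\|(D_k-D_A)v_{\sigma}\|\,d\sigma\Bigr|\longrightarrow0 . $$
Since $e^{-tD^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}e^{isD}ds$, dominated
convergence gives
$$\langle e^{-t\Box_k}v,v'\rangle\longrightarrow\langle e^{-tD_A^2}v,v'\rangle.$$
For fixed $t$, the operators $\Box_k^je^{-t\Box_k}$ are bounded on $L^2$
uniformly in $k$. By the interior estimates in both variables, the kernels of
$e^{-t\Box_k}$ are equicontinuous near $y=y'=0$. Hence they converge at this
point. The $b_{j,k,q}(x)$ converge by the continuity noted above, and their
limits are identified by letting $k\to\infty$ in the first assertion.
\end{proof}

\section{Small eigenvalues}\label{sec:small}

For a fixed smooth psh weight, Berndtsson \cite{Bn} proved that $\Box$ has
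$\bigo((1+\la)^qk^{n-q})$ eigenvalues below $\la\leqslant k$ in degree $q$. We
need an estimate of this kind for weights which vary with $k$, and any positive
power of $\la/k$ will do. We follow his scheme, local mass bound first and
pointwise bound next, but obtain the mass bound from a single auxiliary weight.

\begin{prop}\label{prop:comptage}
For $q\geqslant1$ and $0\leqslant\mu\leqslant1$, the operator $\Box_{k,q}$ has
at most $Ck^n\mu^{1/2}$ eigenvalues in $[0,\mu]$. Consequently
\begin{gather}\label{eq:grand_temps}
\op{Tr}e^{-t\Box_{k,q}}\leqslant Ck^nt^{-1/2},\qquad t\geqslant1.
\end{gather}
\end{prop}

In the proof we use the K\"ahler form $\theta$ and the Laplacian
$\Box=k\Box_k$. Let $\Phi$ be a smooth weight of $L^k$ such that
$i\partial\db\Phi\geqslant m\theta$ for a function $m$. View the $(0,q)$-forms
as $(n,q)$-forms with values in $L^k\otimes E\otimes K_X^{-1}$. The
Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{DeB} then gives, for the
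norms and the adjoint defined by $\Phi$,
\begin{gather}\label{eq:BKN}
\int_X(qm-C_E)|\al|^2\,dV\leqslant\|\db\al\|^2+\|\db^*\al\|^2,
\end{gather}
where $C_E$ depends only on $E$ and $\theta$.

\begin{lemme}\label{lem:masse}
Let $q\geqslant1$ and $\la\geqslant1$. If $\al$ has degree $q$ and
$\langle\Box\al,\al\rangle\leqslant\la\|\al\|^2$, then for every $x$
$$ \int_{B_k(x)}|\al|^2\,dV\leqslant C(\la/k)^{1/2}\|\al\|^2 . $$
\end{lemme}

\begin{proof}
Let $\chi\in\Ci(X,\R)$ satisfy $i\partial\db\chi\geqslant m\theta$. Apply
\eqref{eq:BKN} to the weight $k\psi_k+\chi$ and the form $e^{\chi/2}\al$.
Denoting by $\iota$ the adjoint of $\db\chi\wedge$, and going back to the norms
of the weight $k\psi_k$, the right-hand side is
$$\|\db\al+\tfrac12\db\chi\wedge\al\|^2+\|\db^*\al+\tfrac12\iota\al\|^2 .$$
Since $|\db\chi\wedge\al|^2+|\iota\al|^2=|\db\chi|^2|\al|^2$, we get
\begin{gather}\label{eq:BKN_tordu}
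\int_X(qm-C_E)|\al|^2\,dV\leqslant2\langle\Box\al,\al\rangle
+\frac12\int_X|\db\chi|^2|\al|^2\,dV .
\end{gather}
The function $u=(|z|^2+k^{-1})^{1/2}$ has a bounded gradient and satisfies
$i\partial\db u\geqslant(4u)^{-1}i\partial\db|z|^2$. Choose
$\chi=\la^{1/2}\eta u$, where $\eta$ is a cutoff supported in the chart,
independent of $k$ and equal to $1$ near $x$. Then
$|\db\chi|^2\leqslant C\la$, and we may take
$m=\la^{1/2}(c\sqrt k\,1_{B_k(x)}-C)$ with $c>0$. So \eqref{eq:BKN_tordu} gives
$c(\la k)^{1/2}\int_{B_k(x)}|\al|^2dV\leqslant C\la\|\al\|^2$.
\end{proof}

The next lemma is the place where the estimate uses the ampleness of $L$. The
argument is known, cf. \cite{Don}, \cite{BeBo}.

\begin{lemme}\label{lem:trou}
In degree $q\geqslant1$, the eigenvalues of $\Box$ are bounded below by a
constant $c>0$ independent of $k$.
\end{lemme}

\begin{proof}
Fix $M$ such that $Mi\partial\db\phi_0\geqslant(C_E+1)\theta$. For
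$k\geqslant M$, by \eqref{eq:BKN}, the Laplacian of the weight
$(k-M)\psi_k+M\phi_0$ is at least $1$ in all positive degrees. So for this
weight, every $\db$-closed form $\al$ of positive degree is equal to $\db v$ with
$\|v\|\leqslant\|\al\|$. This weight differs from $k\psi_k$ by at most $MC_0$.
Hence $\|v\|\leqslant C\|\al\|$ for the weight $k\psi_k$.

Let $\al$ be an eigenform of positive degree with eigenvalue $\la$. Replacing it
by $\db\al$ if the latter is nonzero, we may assume that it is closed. Then
$$\|\al\|^2=\langle v,\db^*\al\rangle\leqslant C\|\al\|\,\|\db^*\al\|
=C\la^{1/2}\|\al\|^2. \qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comptage}]
Let $\mathcal{H}_\mu$ be the spectral subspace of $\Box_{k,q}$ for $[0,\mu]$.
Assume first that $k^{-1}\leqslant\mu\leqslant1$. If $\al\in\mathcal{H}_\mu$,
then $\Box_k^j\al\in\mathcal{H}_\mu$ and $\|\Box_k^j\al\|\leqslant\|\al\|$. By
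\eqref{eq:elliptique} and Lemma \ref{lem:masse} with $\la=k\mu$,
$$ |\al(x)|^2\leqslant Ck^n\mu^{1/2}\|\al\|^2 . $$
So an orthonormal basis $(\al_i)$ of $\mathcal{H}_\mu$ satisfies
$\sum_i|\al_i(x)|^2\leqslant r\binom nqCk^n\mu^{1/2}$. Integrating over $X$
gives the bound on $\dim\mathcal{H}_\mu$.

For $c/k\leqslant\mu\leqslant1/k$, the bound follows from the case $\mu=1/k$.
For $\mu<c/k$, the space $\mathcal{H}_\mu$ is zero by Lemma \ref{lem:trou}.

The eigenvalues in $[0,1]$ thus contribute to the trace in
\eqref{eq:grand_temps} at most
$Ck^n\int_0^\infty te^{-t\mu}\mu^{1/2}d\mu=\bigo(k^nt^{-1/2})$. The other ones
contribute at most $e^{1-t}\op{Tr}e^{-\Box_{k,q}}$, which is
$\bigo(k^ne^{-t})$ by Proposition \ref{prop:chaleur}.
\end{proof}

\section{Plurisubharmonic weights}\label{sec:psh}

Let $h$ be a continuous function on $(0,\infty)$ such that
$h(t)=\sum_{j=-n}^0b_jt^j+\bigo(t)$ at $0$ and $h(t)=\bigo(t^{-1/2})$ at
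infinity. Set
$$ \Reg(h)=\int_0^1\Bigl(h(t)-\sum_{j=-n}^0b_jt^j\Bigr)\frac{dt}t
+\int_1^\infty h(t)\frac{dt}t+\sum_{j=-n}^{-1}\frac{b_j}j-\Gamma'(1)\,b_0 . $$
When $h$ decays exponentially, $\Reg(h)$ is the derivative at $s=0$ of the
continuation of $\Gamma(s)^{-1}\int_0^\infty t^{s-1}h(t)\,dt$. We first compute
the symbol of the torsion.

\begin{lemme}\label{lem:symbole}
For any $A\geqslant0$, the function $\Theta_A=\sum_q(-1)^{q+1}q\,h_{A,q}$
satisfies
$$ \Reg(\Theta_A)=\frac r2f\log f,\qquad\text{where }
f=\frac{A^n}{\theta^n}=\prod_j\frac{a_j}{2\pi}. $$
\end{lemme}

\begin{proof}
The formula for $h_{A,q}$ gives
\begin{gather}\label{eq:Theta}
\Theta_A(t)=r\sum_{j=1}^n\frac{a_j}{2\pi(e^{ta_j}-1)}
\prod_{\ell\neq j}\frac{a_\ell}{2\pi}.
\end{gather}
If some $a_j$ vanishes, $\Theta_A$ is a multiple of $1/t$, and
$\Reg(1/t)=0$. Otherwise $\Theta_A=rf\sum_j(e^{ta_j}-1)^{-1}$. The value of
$\Reg$ on $(e^{ta}-1)^{-1}$ is the derivative at $0$ of $a^{-s}\zeta(s)$, where
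$\zeta$ is the Riemann zeta function. This derivative is
$\frac12\log(a/2\pi)$.
\end{proof}

\begin{prop}\label{prop:torsion}
Let $(\psi_k)$ be admissible. Then $|\wt T_k(\psi_k)|\leqslant Ck^n$ for large
$k$, with constants depending only on the $C_m$. If moreover $\psi\in\W$ is psh
and $(\psi_k)$ freezes to $\om_\psi(x)$ at almost every $x$, then
$$ k^{-n}\,\wt T_k(\psi_k)\longrightarrow\frac r2\Ent(\psi). $$
\end{prop}

\begin{proof}
By Lemma \ref{lem:trou}, $\Box_{k,q}$ has no kernel for $q\geqslant1$. So
$k^{-n}\wt T_k(\psi_k)=\Reg(H_k)$ with
$$ H_k(t)=k^{-n}\sum_{q\geqslant1}(-1)^{q+1}q\op{Tr}e^{-t\Box_{k,q}}
=\int_X\sum_{q\geqslant1}(-1)^{q+1}q\,h_{k,q}(t,x)\,dV(x). $$
By Proposition \ref{prop:chaleur}, the coefficients of $H_k$ at $0$ are bounded
and its remainder is $\bigo(t)$ uniformly in $k$. By \eqref{eq:grand_temps},
$|H_k(t)|\leqslant Ct^{-1/2}$ for $t\geqslant1$. This proves the first
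assertion.

Under the freezing assumption, Proposition \ref{prop:chaleur} and bounded
convergence in $x$ show that
$$ H_k(t)\longrightarrow H(t):=\int_X\Theta_{\om_\psi(x)}(t)\,dV(x) $$
for each $t>0$, and that the coefficients of $H_k$ at $0$ converge to those of
$H$. By the uniform bounds above and dominated convergence in $t$, we get
$\Reg(H_k)\to\Reg(H)$. Finally, \eqref{eq:Theta} shows that for bounded
$A\geqslant0$, we have $0\leqslant\Theta_A\leqslant C/t$ and the remainder of
$\Theta_A$ at $0$ is uniformly $\bigo(t)$. So $\Reg$ commutes with the integral
over $X$, and Lemma \ref{lem:symbole} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:det} for psh weights]
Let $\psi\in\W_\Lambda$ be psh and $0<\ep\leqslant1$. Let $\psi_k$ be the weight
$\psi^\delta$ of Lemma \ref{lem:regularisation} for $\delta=\ep k^{-1/2}$. This
sequence is admissible, with constants depending only on $\Lambda$ and $\ep$,
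and it freezes to $\om_\psi(x)$ almost everywhere. The constant sequence
$\phi_0$ is also admissible and freezes everywhere to $\om_0$.

The $\psi_k$ belong to a set $\W_{\Lambda'}$ with $\Lambda'$ independent of
$\ep$, and $|\psi_k-\psi|\leqslant C\ep^2/k$. So by \eqref{eq:lipschitz} and
\eqref{eq:anomalie_bis},
$$ \bigl|\Lk(\psi)-rk^{n+1}\En(\psi)-k^n\En_\gamma(\psi)
-\wt T_k(\psi_k)+\wt T_k(\phi_0)\bigr|\leqslant C(\ep^2k^n+k^{n-1}), $$
where $C$ depends only on $\Lambda$. Divide by $k^n$, let $k\to\infty$ using
Proposition \ref{prop:torsion}, and then let $\ep\to0$. This gives the
expansion.

Taking $\ep=1$ and using the first assertion of Proposition \ref{prop:torsion}
gives the uniform estimate for $k\geqslant k_0(\Lambda)$. For the remaining
values of $k$ it follows from \eqref{eq:lipschitz}.
\end{proof}

\section{Envelopes}\label{sec:envelopes}

We use two known properties of the envelope.
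\begin{itemize}
\item[-] For any $\Lambda$ there exists $\Lambda'$ such that
$P(\W_\Lambda)\subset\W_{\Lambda'}$, cf. \cite{Be19} and
\cite[Theorem 2.5]{DR}.
\item[-] The measure $\om_{P\phi}^n$ vanishes on the open set
$\{P\phi<\phi\}$, cf. \cite{BT} and \cite{BeBo}.
\end{itemize}
So it remains to show that $\Lk(\phi)$ and $\Lk(P\phi)$ agree up to $o(k^n)$.

For a continuous weight $\Phi$ of $L^k$, write
$\|s\|_\Phi^2=\int_X|s|^2e^{-\Phi}dV$. Let $K_\Phi=\sum_i|s_i|^2e^{-\Phi}$ be
the Bergman density, where $(s_i)$ is an orthonormal basis of
$H^0(X,L^k\otimes E)$ for this norm. At any point $x$, it lies between the
supremum of $|s(x)|^2e^{-\Phi(x)}$ over the unit sections and $r$ times this
supremum. The following bounds are variants of those of Berman \cite{Be09}.

\begin{lemme}\label{lem:bergman}
Let $\phi\in\W_\Lambda$, $\psi=P\phi$ and $g=\phi-\psi\geqslant0$.
\begin{enumerate}
\item For $0\leqslant\sigma\leqslant k$, we have
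$K_{k\psi+\sigma g}\leqslant Ck^ne^{-\sigma g}$, where $C$ depends only on
$\Lambda$.
\item For each fixed $\sigma\geqslant0$, we have
$k^{-n}K_{k\psi+\sigma g}\to0$ almost everywhere on $\{g>0\}$.
\end{enumerate}
\end{lemme}

\begin{proof}
Since the curvature of $E$ is bounded, there is $M>0$ such that
$dd^c\log|s|^2\geqslant-M\om_0$ for every nonzero local holomorphic section $s$
of $E$. The weight $\Phi=k\psi+\sigma g$ is a convex combination of $k\psi$ and
$k\phi$. So $dd^c\Phi\leqslant Ck\theta$ and $\Phi\leqslant k\phi$.

Let $s$ be a holomorphic section with $\|s\|_\Phi=1$. In the chart at any point
$x$, the function $|s|^2e^{-\Phi+Ck|z|^2}$ has a psh logarithm, so it is
subharmonic. The mean value inequality on $B_k(x)$ gives
$|s|^2\leqslant C_1k^ne^{\Phi}\leqslant C_1k^ne^{k\phi}$. Therefore
$$ \chi=\frac1{k+M}\Bigl(\log\frac{|s|^2}{C_1k^n}+M\phi_0\Bigr) $$
is a possibly singular psh weight of $L$, and
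$\chi\leqslant\phi+M\Lambda/(k+M)$. By definition of the envelope,
$\chi\leqslant\psi+M\Lambda/(k+M)$. Hence $|s|^2\leqslant Ck^ne^{k\psi}$, which
proves the first assertion.

For fixed $\sigma$, the weights $k\psi+\sigma g$ and $k\psi$ differ by a
function bounded independently of $k$. So it suffices to prove the second
assertion for $\sigma=0$. Being locally in $W^{2,p}$ with $p>2n$, the weight
$\psi$ has at almost every point a second order Taylor expansion, given by its
weak derivatives \cite[Section 6.2]{EG}. Furthermore $f_\psi=0$ almost
everywhere on $\{g>0\}$. Let $x$ be a point with these two properties. In
suitable coordinates centered at $x$ and a suitable holomorphic frame of $L$,
$$ \psi(z)=\sum a_j|z_j|^2+o(|z|^2),\qquad a_1=0. $$
Fix $R>0$, and consider the polydisc defined by $|z_1|<Rk^{-1/2}$ and
$|z_j|<k^{-1/2}$ for $j\geqslant2$. For $k$ large, we have $k\psi\leqslant C$ on
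it, with $C$ independent of $R$. The mean value inequality on this polydisc,
applied to the components of $s$ in a holomorphic frame of $E$, gives
$|s(x)|^2\leqslant Ck^nR^{-2}\|s\|^2_{k\psi}$. So
$\limsup k^{-n}K_{k\psi}(x)\leqslant CR^{-2}$ for every $R$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theo:det}]
Differentiating the Gram determinant along the segment $k\psi+\sigma g$, we get
$$ k^{-n}\bigl(\Lk(\phi)-\Lk(\psi)\bigr)
=\int_0^kd\sigma\int_{\{g>0\}}g\,k^{-n}K_{k\psi+\sigma g}\,dV . $$
By Lemma \ref{lem:bergman}, the integrand is nonnegative, tends to $0$ almost
everywhere, and is at most $Cge^{-\sigma g}$. The integral of this last function
over $(0,\infty)\times\{g>0\}$ is at most $C\int_XdV$. So
$\Lk(\phi)-\Lk(\psi)$ is $\bigo(k^n)$ uniformly on $\W_\Lambda$, and it is
$o(k^n)$ by dominated convergence. We conclude by applying the result of
Section \ref{sec:psh} to $\psi$.
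\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:torsion}]
Solve \eqref{eq:anomalie} for $T_k(\phi)$. Then use Theorem \ref{theo:det} for
$\Lk(\phi)$, formula \eqref{eq:BV} for $T_k(\phi_0)$, and the equality
$\int_Xf_\psi\,dV=\int_Xf_{\phi_0}\,dV$. If $\om_\phi\geqslant0$, then
$\psi=\phi$.
\end{proof}

\section{Equidistribution}\label{sec:fekete}

In this section $E$ is trivial. With $V=\int_X\om_0^n/n!$, we have
$N=Vk^n+\bigo(k^{n-1})$. As in \cite{BBW} and \cite{DMN}, we perturb the weight
in the maximum
$$ \Dk(\phi)=\max_{\bx\in X^N}\log D_\phi(\bx). $$
The new input is the sharp remainder in the next lemma.

\begin{lemme}\label{lem:max}
We have $\Dk(\phi)=N\log N-k^{n+1}\En(P\phi)+\bigo(k^n)$ uniformly in
$\phi\in\W_\Lambda$.
\end{lemme}

\begin{proof}
Expanding the determinants gives
$\int_{X^N}D_\phi\,dV^{\otimes N}=N!\det G_k(\phi)$. So
$\Dk(\phi)\geqslant N\log N-\Lk(\phi)-CN$. On the other hand, by Hadamard's
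inequality in an orthonormal basis for $\phi$, and Lemma \ref{lem:bergman} with
$\sigma=k$,
$$ D_\phi(\bx)\leqslant\det G_k(\phi)\prod_jK_{k\phi}(x_j)
\leqslant(Ck^n)^N\det G_k(\phi). $$
So $\Dk(\phi)=N\log N-\Lk(\phi)+\bigo(N)$, and we apply the uniform estimate of
Theorem \ref{theo:det}.
\end{proof}

We also need a quantitative form of the differentiability of $\En\circ P$
proved in \cite{BeBo}.

\begin{lemme}\label{lem:quadratique}
There exists $C$ such that for any $\phi\in\W$ and $v\in\Ci(X,\R)$,
$$ \En(P(\phi+v))\geqslant\En(P\phi)+V\int_Xv\,d\mu_\phi-C\sup|dv|^2 . $$
\end{lemme}

\begin{proof}
Set $\psi=P\phi$, $\psi'=P(\phi+v)$ and $w=\psi'-\psi$. Let $m=\om_\psi^n/n!$
and $m'=\om_{\psi'}^n/n!$. Then $m-m'=-dd^cw\wedge S$, for the closed positive
form
$$ S=\frac1{n!}\sum_{j=0}^{n-1}\om_\psi^j\wedge\om_{\psi'}^{n-1-j}. $$
The bilinear form $Q(a,b)=\int_Xda\wedge d^cb\wedge S$ is symmetric and
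nonnegative, and $\int a\,d(m-m')=Q(a,w)$.

Since $m$ is carried by $\{\psi=\phi\}$, we have $w\leqslant v$ almost
everywhere for $m$. Similarly $w\geqslant v$ almost everywhere for $m'$. Hence
$Q(w,w)\leqslant Q(v,w)$. By the Cauchy--Schwarz inequality,
$$ Q(v,w)\leqslant Q(v,v)\leqslant C\sup|dv|^2\int_X\theta\wedge S, $$
and the last integral depends only on cohomology classes. By
\eqref{eq:derivee}, $\En$ is concave on the segment from $\psi$ to $\psi'$.
Therefore
$$ \En(\psi')-\En(\psi)\geqslant\int w\,dm'\geqslant\int v\,dm'
=\int v\,dm-Q(v,w). \qedhere$$
\end{proof}

\begin{prop}\label{prop:transport}
Let $\phi\in\W_\Lambda$. For $k$ large and any $\bx\in X^N$,
$$ W(\delta_\bx,\mu_\phi)^2\leqslant C\Bigl(\varepsilon(\bx)+\frac1k\Bigr),
\qquad\text{where }\
\varepsilon(\bx)=\frac{\Dk(\phi)-\log D_\phi(\bx)}{kN} $$
and $C$ depends only on $\Lambda$.
\end{prop}

\begin{proof}
Let $t=(\varepsilon(\bx)+k^{-1})^{1/2}$. We may assume that $t\leqslant1$,
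since $W$ is at most the diameter of $X$. Let $u$ be $1$-Lipschitz and vanish
at some point. Convolution in charts and a partition of unity give a smooth
function $u_t$ with
$$ |u_t-u|\leqslant Ct,\qquad|du_t|\leqslant C,\qquad
|\nabla^2u_t|\leqslant Ct^{-1}. $$
Set $v=tu_t$. Then $\phi+v\in\W_{\Lambda'}$, where $\Lambda'$ depends only on
$\Lambda$. We have
$$ \Dk(\phi+v)\geqslant\log D_{\phi+v}(\bx)
=\Dk(\phi)-kN\varepsilon(\bx)-kN\int v\,d\delta_\bx . $$
On the other hand, by Lemmas \ref{lem:max} and \ref{lem:quadratique},
$$ \Dk(\phi+v)\leqslant\Dk(\phi)-Vk^{n+1}\int v\,d\mu_\phi
+Ck^{n+1}t^2+Ck^n . $$
Since $v$ is bounded and $kN=Vk^{n+1}+\bigo(k^n)$, it follows that
$$ \int v\,d(\mu_\phi-\delta_\bx)\leqslant\varepsilon(\bx)+Ct^2+Ck^{-1}
\leqslant C't^2. $$
Dividing by $t$ and using $|u_t-u|\leqslant Ct$, we obtain
$\int u\,d(\mu_\phi-\delta_\bx)\leqslant Ct$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:fekete}]
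The upper bound is the case $\varepsilon(\bx)=0$ of Proposition
\ref{prop:transport}. For the lower bound, recall that $\mu_\phi$ has a bounded
density. So for $c$ small, the balls of radius $ck^{-1/2}$ centered at the
$x_j$ have total $\mu_\phi$-measure at most $1/2$. Testing against the distance
to $\{x_1,\dots,x_N\}$ gives $W(\delta_\bx,\mu_\phi)\geqslant\frac c2k^{-1/2}$.
\end{proof}

\section{A counterexample for big line bundles}\label{sec:big}

Definition \eqref{eq:def_torsion} makes sense for any line bundle. The
following example, in which $E$ is trivial, shows that Theorem
\ref{theo:torsion} needs more than bigness and semipositivity.

\begin{prop}
There exist a projective surface $X$ and a big line bundle $L\to X$ with a
smooth psh weight $\phi$, such that $T_k(\phi)>e^k$ for infinitely many $k$.
\end{prop}

\begin{proof}
Let $Y$ be an elliptic curve and $A\to Y$ a positive Hermitian line bundle. Let
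$\pi:X\to Y$ be the bundle of rank one quotients of $\C\oplus A$, with a fixed
K\"ahler form. The tautological quotient bundle $H\to X$ has a smooth
semipositive metric. For $F\in\op{Pic}^0(Y)$, endowed with its flat metric, and
$k\geqslant1$,
$$ H^q(X,H^k\otimes\pi^*F)=\bigoplus_{j=0}^kH^q(Y,A^j\otimes F). $$
So $H\otimes\pi^*F$ is big and semipositive. Moreover $H^2$ always vanishes,
and $H^1$ has dimension $1$ if $F$ is trivial and $0$ otherwise.

Let $\tau_k(F)$ be the torsion of $H^k\otimes\pi^*F$. Locally in $F$, the
Laplacians form a smooth family of elliptic operators on a fixed smooth bundle.
So $\tau_k$ is continuous away from the trivial bundle. As $F$ tends to the
trivial bundle, exactly one eigenvalue $\la(F)>0$ in degree $1$ tends to $0$,
and the other eigenvalues in degrees $1$ and $2$ stay away from $0$. Hence for
fixed $k$, $\tau_k(F)=-\log\la(F)+\bigo(1)$ tends to $+\infty$.

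It follows that
$$ U_k=\{F\in\op{Pic}^0(Y);\ F^k\text{ is nontrivial and }\tau_k(F^k)>e^k\} $$
is open, and that its closure contains all the $k$-torsion points. So
$\bigcup_{k\geqslant m}U_k$ is open and dense for every $m$. By Baire's theorem,
some $F$ belongs to infinitely many $U_k$, and we take $L=H\otimes\pi^*F$.
\end{proof}

\end{document}
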